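\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{introquestion}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Citation}[theorem]{Citation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{introexample}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}

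\title{Soluble groups of type $\FP_\infty$ over the rationals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every soluble group of type $\FP_\infty$ over $\Q$ is constructible.
In particular, such a group is finitely presented and virtually torsion-free.
This extends Kropholler's theorem from integral to rational coefficients and removes the hypothesis ``nilpotent-by-polycyclic'' from the corresponding result of Bridson and Kropholler.
The problem is to exclude an infinite elementary abelian normal subgroup.
To this end, we twist infinite cycles by characters of that subgroup and pair them with cocycles provided by the finiteness condition.
The resulting obstructions allow us to carry Hall's generic freeness over to a situation where the group algebra is not Noetherian.
\end{abstract}

\maketitle

\section*{Introduction}

Let $R$ be a non-zero commutative ring.
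A group $G$ is of \emph{type $\FP_n$ over $R$} if the trivial $RG$-module $R$ has a projective resolution that is finitely generated up to degree $n$.
It is of \emph{type $\FP_\infty$ over $R$} if this holds for all $n$.
The basic soluble examples are the \emph{constructible} groups of Baumslag and Bieri~\cite{BB}, which are built from the trivial group by finitely many finite extensions and ascending HNN extensions.
A theorem of Kropholler~\cite{Kro86,Kro93} says that over $\Z$ there are no further soluble examples; see~\cite{KMPN,Golfis} for other characterizations of this class.

Over $\Q$ the situation is different, because locally finite groups are rationally acyclic.
The argument that bounds the torsion in the integral case is not available, and no finite part of the condition bounds the torsion at all.

\begin{introexample}
Let $A_n \leq \mathrm{GL}_n(\Z[1/p])$ be the group of upper triangular matrices whose first and last diagonal entries are $1$.
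By Abels and Brown~\cite{AB} it is of type $\FP_{n-2}$.
The same holds for its quotient by an infinite cyclic central subgroup, and this quotient contains the infinite torsion group $\Z[1/p]/\Z$.
\end{introexample}

\begin{introquestion}\label{que:main}
Is every soluble group of type $\FP_\infty$ over $\Q$ constructible?
\end{introquestion}

The rational cohomological dimension of such a group equals its Hirsch length.
The study of soluble groups with the latter property, torsion included, goes back to Gildenhuys and Strebel~\cite{GS}.
A positive answer to Question~\ref{que:main} is predicted by the conjectural description of the cohomological dimension of elementary amenable groups due to Bridson and Kropholler~\cite[Part III]{BK}, who obtained it for nilpotent-by-polycyclic groups.
The companion problem for homological dimension was solved by Kropholler and Mart\'inez-P\'erez~\cite{KMP}.
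We answer Question~\ref{que:main} in general.

\begin{introtheorem}\label{thm:main}
Every soluble group of type $\FP_\infty$ over $\Q$ is constructible.
\end{introtheorem}

\begin{introcorollary}\label{cor:main}
A virtually soluble group is of type $\FP_\infty$ over $\Q$ if and only if it is of type $\FP_\infty$ over $\Z$.
In that case it is finitely presented and virtually torsion-free.
\end{introcorollary}

The nilpotent-by-polycyclic case is an input to our proof.
We make no claim about elementary amenable groups that are not virtually soluble, nor about coefficients of positive characteristic.

\subsection*{Cycles and walls}

A standard reduction leads to an extension $1 \to A \to G \to Q \to 1$ in which $Q$ is constructible and $A$ is an infinite $\F_\ell Q$-module.
A linear form on $A$ divides $Q$ into the points near which it vanishes and the remaining points, which we call blocked.
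Suppose that blocked points form walls that cut a very large piece out of an infinite cycle in $Q$.
If $G$ is of type $\FP_\infty$ over $\Q$, then certain cocycles have to vanish on this piece (Proposition~\ref{prop:pairing}).
This is a rational counterpart of the way in which valuations are used by Bieri and Strebel~\cite{BS80} and by \AA berg~\cite{Aberg}.

\subsection*{Modules over constructible groups}

To build walls we need to know the structure of $A$.
For polycyclic $Q$ this is supplied by the theory of Hall~\cite{Hall} and Roseblade~\cite{Roseblade}, which depends on $\F_\ell Q$ being Noetherian.
Its conclusions fail for constructible groups.
For instance, $\Z[1/2] \rtimes \Z$ has infinite simple modules over finite fields, consisting of locally constant functions on $\Q_2$.
We follow the scheme of Hall and Roseblade, including the use of Bergman's logarithmic limit sets~\cite{Bergman}, along a normal series of $Q$.
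We show that the scheme can only break down in ways that are excluded by the obstruction above.
It follows that $A$ is a linear object over a function field (Theorem~\ref{thm:finite-rank}).

Two cases remain.
In the first, $Q$ contains a Frobenius map and we write down the walls explicitly.
In the second, $G$ is not even of type $\FP_2$ over $\Q$.
For polycyclic quotients and integral coefficients, failures of this kind were found by Brookes, Roseblade and Wilson~\cite{BRW}.

\subsection*{Organization of the paper}

Section~\ref{sec:background} collects the results that we quote.
In Section~\ref{sec:minimal} we normalize a hypothetical counterexample.
The cohomological obstruction and two applications are proved in Section~\ref{sec:walls}.
Section~\ref{sec:generic} contains a version of generic freeness, which is applied to $A$ in Section~\ref{sec:rank}.
The two remaining cases are excluded in Section~\ref{sec:cases}, and Section~\ref{sec:final} completes the proof.

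\section{Background on soluble groups}\label{sec:background}

We write $h(G)$ for the Hirsch length of $G$ and refer to~\cite{LR} for basic facts on soluble minimax groups.
Modules are left modules, and $\ell$ denotes a prime.

\begin{Citation}\label{cit:known}
Let $G$ be a soluble group.
\begin{enumerate}
\item If $G$ is of type $\FP_\infty$ over $\Q$, then $\cd_\Q G = h(G) < \infty$ \cite{Kro93,Stammbach}.
\item If $G$ is countable and nilpotent-by-polycyclic with $\cd_\Q G = h(G) < \infty$, then $G$ is constructible \cite[Part III]{BK}.
\end{enumerate}
\end{Citation}

\begin{Citation}[\cite{BB,BS82}]\label{cit:constructible}
Constructible soluble groups are finitely presented, of type $\FP_\infty$ over $\Z$, minimax and virtually torsion-free.
Their quotients and their subgroups of finite index are constructible.
Each of them has a subgroup $Q$ of finite index with a torsion-free nilpotent normal subgroup $N$ such that $Q/N$ is free abelian and
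\[
\tau N_0 \tau^{-1} \leq N_0, \qquad N = \bigcup_{n \geq 0} \tau^{-n} N_0 \tau^{n}
\]
for some $\tau \in Q$ and some finitely generated $N_0 \leq N$.
\end{Citation}

We call such an element $\tau$ \emph{contracting}.
Positive powers of $\tau$ are contracting.
So is $n\tau$ for $n \in N$, as one sees by enlarging $N_0$ until it contains $n$.

\begin{lemma}\label{lem:quotient}
Let $G$ be of type $\FP_\infty$ over $\Q$ and let $Y$ be a normal subgroup whose rational homology is finite dimensional in each degree.
Then $G/Y$ is of type $\FP_\infty$ over $\Q$.
\end{lemma}
\begin{proof}
Taking $Y$-coinvariants in a resolution of finite type gives a complex of finitely generated free $\Q[G/Y]$-modules with $H_0 = \Q$ and finite dimensional higher homology.
If $G/Y$ is of type $\FP_n$, then so is every finite dimensional module, and the complex shows that $H_0$ is of type $\FP_{n+1}$.
\end{proof}

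\begin{Citation}[\cite{Roseblade}]\label{cit:roseblade}
If $H$ is virtually polycyclic, then every non-zero finitely generated $\F_\ell H$-module has a non-zero finite quotient.
\end{Citation}

\begin{Citation}[{\cite[Chapter 11]{Passman}}]\label{cit:AR}
Let $H$ be a finitely generated nilpotent group, $I$ an ideal of $\F_\ell H$, and $M' \leq M$ finitely generated modules.
Then $M' \cap I^n M \leq I M'$ for some $n$.
\end{Citation}

Let $Y$ be a free abelian group of finite rank.
The \emph{tropical variety} of a closed subset of $\operatorname{Spec} \F_\ell Y$ is the set of homomorphisms $Y \to \R$ induced by real valuations of the residue fields of its points.
It does not change if we pass to a subgroup of finite index in $Y$.

\begin{Citation}[{\cite{BG}, \cite[Section 3.3]{MS}}]\label{cit:tropical}
The tropical variety of an irreducible closed subset of dimension $d$ is the support of a finite rational fan of pure dimension $d$ that is connected through codimension one.
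\end{Citation}

\section{Minimal counterexamples}\label{sec:minimal}

\begin{definition}
An extension $1 \to A \to G \xrightarrow{\pi} Q \to 1$ is \emph{bad} if $G$ is of type $\FP_\infty$ over $\Q$, the group $Q$ is constructible and soluble, and $A$ is an infinite elementary abelian $\ell$-group.
It is \emph{minimal} if $h(Q)$ is as small as possible.
\end{definition}

In a bad extension $A$ is a finitely generated $\F_\ell Q$-module, since $Q$ is finitely presented.
We may replace $G$ by a subgroup of finite index and, by Lemma~\ref{lem:quotient}, we may replace $A$ by an infinite quotient.

\begin{lemma}\label{lem:bad-exists}
If Theorem~\ref{thm:main} fails, then there is a bad extension.
\end{lemma}
\begin{proof}
Let $G$ be a counterexample and let $T$ be its largest normal torsion subgroup.
Since $G$ is finitely generated and $h(G) < \infty$, the group $G/T$ is minimax and virtually nilpotent-by-abelian.
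It is constructible by Lemma~\ref{lem:quotient} and Citation~\ref{cit:known}.
A finite-by-constructible soluble group is virtually torsion-free, and hence constructible.
So $T$ is infinite.

Factor out the first term of the derived series of $T$ that has infinite index in $T$, and pass to a subgroup of finite index.
This makes $T$ abelian.
Being a finitely generated module, it has finite exponent, so $T/\ell T$ is infinite for some prime $\ell$.
\end{proof}

\begin{lemma}\label{lem:faithful}
In a minimal bad extension with $Q$ torsion-free, $Q$ acts faithfully on $A$.
\end{lemma}
\begin{proof}
Otherwise the kernel contains a non-trivial abelian normal subgroup $Y$ of $Q$.
The group $A$ is central in $\pi^{-1}(Y)$, so $g \mapsto g^{2\ell}$ is an endomorphism of $\pi^{-1}(Y)$.
Its image is normal in $G$, is isomorphic to $Y$, and meets $A$ trivially.
By Lemma~\ref{lem:quotient}, factoring it out gives a bad extension of smaller Hirsch length.
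\end{proof}

\begin{proposition}\label{prop:normalize}
If there is a bad extension, then there is a minimal one in which $Q$, $N$, $\tau$ are as in Citation~\ref{cit:constructible} and the following hold.
\begin{enumerate}
\item $Q = E \rtimes P$, where $1 \neq E \leq N$, the group $P$ is poly-$\Z$, and $\tau \in P$.
\item There is a series $1 = E_0 < E_1 < \dots < E_m = E$ of normal subgroups of $Q$ whose factors $U$ are torsion-free and centralized by $N$.
Each $U \otimes \Q$ is irreducible under every subgroup of finite index in $Q$.
\item Every non-zero submodule of $A$ has finite index, and $A$ is simple or residually finite.
\end{enumerate}
In $(2)$ we can identify $U \otimes \Q$ with a number field $k$ on which $Q$ acts through $k^\times$, and $\tau$ acts as an algebraic integer that is not a unit.
\end{proposition}
\begin{proof}
The eigenvalues of $\tau$ on the rational Lie algebra of $N$ are algebraic integers.
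The generalized eigenspaces of the non-units span a rational ideal.
It is $Q$-invariant because $Q/N$ is abelian.
Let $E \leq N$ be the corresponding isolated subgroup.
Then $N/E$ is finitely generated, so $Q/E$ is polycyclic.
After passing to a subgroup of finite index, a central series can be refined as in (2).

Let $P'$ be of finite index in $Q/E$ and let $U$ be a factor.
A power of $\tau$ acts on $H^*(P' \cap N/E; U \otimes \Q)$ with eigenvalues that are not units.
Thus $H^2(P'; U \otimes \Q) = 0$, and every extension of $P'$ by $U$ has finite order $e$.
It has finite index in a split extension by $\frac{1}{e}U$, so it splits over a subgroup of finite index.
Applying this to the factors from the top down, we obtain the splitting in (1) on a subgroup of finite index.
We have $E \neq 1$ by Citation~\ref{cit:known}.
Note that every subgroup of finite index contains one that again satisfies (1) and (2).

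By Zorn's lemma $A$ has an infinite quotient all of whose proper quotients are finite.
If it is not residually finite, it has a simple submodule of finite index.
In that case we pass to a subgroup of finite index in $G$ that satisfies (1) and (2) and meets $A$ in this submodule.
By Clifford's theorem the new module has an infinite simple quotient.
\end{proof}

\begin{notation}
Until the end of Section~\ref{sec:cases} we fix an extension as in Proposition~\ref{prop:normalize}.
We put $R_j = \F_\ell E_j$ and $Z = E_1$, and let $K$ be the field of fractions of $R_1$.
A \emph{character} is a non-zero homomorphism $\psi \colon Q \to \Z$ that vanishes on $N$.
We write $P_\psi = P \cap \ker \psi$.
\end{notation}

\section{Cycles and walls}\label{sec:walls}

\subsection{The obstruction}

This subsection applies to any bad extension.
We fix left invariant word metrics on $G$ and $Q$.
An \emph{$n$-chain} in $Q$ is a possibly infinite $\C$-linear combination of $(n+1)$-tuples in $Q$ of uniformly bounded diameter.
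The least such bound is its \emph{mesh}.
These chains compute $H_*(Q;\C^Q)$, which is the dual of $H^*(Q;\C Q)$.

Let $\Gamma \leq Q$.
Given a homogeneous cocycle $Q^{n+1} \to \C[Q/\Gamma]$, the coefficient of the trivial coset is a function $c \colon Q^{n+1} \to \C$, which we call a \emph{$\Gamma$-cocycle}.
For every $r$, the tuples of diameter at most $r$ in its support form finitely many $\Gamma$-orbits.
A subset $X \subseteq Q$ is \emph{transverse} to $\Gamma$ if it meets each bounded neighborhood of $\Gamma$ in a finite set.
Then $c(z)$ is defined for all chains $z$ with vertices in $X$.

\begin{definition}
A \emph{phase} on a subgroup $H \leq Q$ is a function $\xi \colon \pi^{-1}(H) \to \F_\ell$ with $\xi(ag) = \xi(a) + \xi(g)$ for all $a \in A$.
A point $q \in H$ is \emph{$r$-flat} if $\xi$ is constant on the ball of radius $r$ in $\pi^{-1}(H)$ around one, hence every, preimage of $q$.
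For a finite set $\Phi \subseteq A$, the point $q$ is \emph{$\Phi$-blocked} if $\xi$ does not vanish on $q\Phi$.
\end{definition}

We will often use that points at bounded distance from $\Phi$-blocked points are $\Phi'$-blocked, where $\Phi'$ depends only on $\Phi$ and the bound.

\begin{proposition}\label{prop:pairing}
Let $\Gamma \leq Q$ be polycyclic, let $c$ be a $\Gamma$-cocycle of degree $n$, let $X \subseteq H$ be transverse to $\Gamma$, and let $\rho > 0$.
There is an $r$ with the following property.
Let $(\xi_L)$ be a sequence of phases on $H$, and let $(z_L)$ be $n$-chains of mesh at most $\rho$ with vertices in $X$.
Suppose that
\begin{enumerate}
\item $\xi_L$ eventually vanishes on each finite subset of $\pi^{-1}(H)$ and on each finitely generated $\Gamma$-submodule of $A$,
\item the vertices of $z_L$ are $r$-flat for $\xi_L$,
\item the vertices of $\partial z_L$ are $\Phi$-blocked for some $\Phi$ independent of $L$,
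\item the vertices of $z_L$ are $\Phi_L$-blocked for some $\Phi_L$.
\end{enumerate}
Then $c(z_L) = 0$ for all large $L$.
\end{proposition}
\begin{proof}
Let $B(Y)$ denote the complex of finite combinations of tuples in a set $Y$.
Since $A$ is locally finite, $\C \otimes_A B(\pi^{-1}(Y))$ has the homology of a point for every non-empty $Y \subseteq Q$.
By acyclic carriers there is a $Q$-equivariant chain map $s \colon B(Q) \to \C \otimes_A B(G)$ such that $s(\sigma)$ lies over the vertices of $\sigma$.
Moreover $\pi s$ is homotopic to the identity by a homotopy carried by the vertices of $\sigma$.
Let $r$ bound the diameters of the tuples in $s(\sigma)$ for all $\sigma$ of degree at most $n$ and diameter at most $\rho$.

The module $\C[Q/\Gamma]$ is the direct limit of the modules $\C[G/G_1]$, where $G_1$ runs over the finitely generated subgroups with $\pi(G_1) = \Gamma$.
The cohomology of $G$ commutes with direct limits of complex modules~\cite{Brown}.
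Hence for some $G_1$ there is a $G_1$-cocycle $\tilde c$ on $G$ with
\[
\sum_{a \in A/M} \tilde c(a\sigma) = c(\pi\sigma), \qquad M = G_1 \cap A.
\]
Here $M$ is a finitely generated $\Gamma$-module, as $\Gamma$ is finitely presented.

Let $L$ be so large that $\xi = \xi_L$ vanishes on $M$.
Put $\zeta = e^{2\pi i/\ell}$ and $\chi(a) = \zeta^{\xi(a)}$.
Let $D$ be the quotient of $B(G)$ by the relations $a\sigma = \chi(a)\sigma$.
Then
\[
c_\chi(\sigma) = \sum_{a \in A/M} \chi(a)^{-1} \tilde c(a\sigma)
\]
is a cocycle on $D$.
For $\sigma = (g_0,\dots,g_i)$, the element $\zeta^{-\xi(g_0)}\sigma \in D$ only depends on the $A$-orbit of $\sigma$.
This assignment commutes with the boundary if $\xi$ is constant on $\sigma$.
By (2) it turns $s(z_L)$ into an infinite chain $y$ in $D$ whose boundary lies over the vertices of $\partial z_L$.

The tuples of diameter at most $r$ that lie over $X$ and in the support of $\tilde c$ form finitely many $M$-orbits.
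For large $L$ the phase vanishes on their vertices, which gives $c_\chi(y) = c(\pi s z_L)$.
By (1) and (3), the vertices of $\partial z_L$ leave every finite set.
Therefore $c_\chi(y) = c(z_L)$ for large $L$.

For each vertex $q$ of $z_L$ choose $a_q \in q\Phi \cup q\Phi_L$ with $\chi(a_q) \neq 1$, taking $a_q \in q\Phi$ if possible.
Let $\sigma$ be a tuple lying over such vertices.
Let $F_\sigma \leq A$ be generated by the $a_q$ with $q \in \pi\sigma$ and by the quotients $g_i g_j^{-1}$ of vertices of $\sigma$ that lie in $A$.
This is a finite group on which $\chi$ is non-trivial.
The tuples in $F_\sigma\{g_0,\dots,g_i\}$ span the subcomplex $\C_\chi \otimes_{F_\sigma} B(F_\sigma\{g_0,\dots,g_i\})$ of $D$, which has no homology in any degree.
These subcomplexes carry an operator $\eta$ with $\partial\eta + \eta\partial = \mathrm{id}$.

By (4) the chain $\eta y$ has finite mesh, so $c_\chi(\partial \eta y) = 0$ and $c_\chi(y) = c_\chi(\eta\partial y)$.
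By (3) the mesh of $\eta\partial y$ is bounded independently of $L$.
So $c_\chi$ only sees terms of $\eta\partial y$ that lie over a fixed finite subset of $X$.
For large $L$ there are none.
\end{proof}

\subsection{Two applications}

We return to the extension of Proposition~\ref{prop:normalize}.

\begin{lemma}\label{lem:flat}
There are a cycle $[P]$ with vertices in $P$, a finitely generated subgroup $\Gamma \leq E$, and a $\Gamma$-cocycle $c$ on $Q$ with $c([P]) \neq 0$.
\end{lemma}
\begin{proof}
As $P$ is a Poincar\'e duality group, there is a cocycle with values in $\C P$ that is non-zero on some cycle $[P]$.
Pull it back to $Q$ and lift it from $\C[Q/E]$ to $\C[Q/\Gamma_0]$ with $\Gamma_0 \leq E$ finitely generated.
Only finitely many cosets inside $E$ occur in its values on the tuples of $[P]$.
Let $\Gamma$ be generated by these cosets and $\Gamma_0$.
\end{proof}

For a character $\psi$, a \emph{$\psi$-filtration} is an ascending chain $(A_n)_{n \in \Z}$ of subspaces with union $A$ such that $qA_n = A_{n+\psi(q)}$.

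\begin{lemma}\label{lem:phase}
Let $(A_n)$ be a $\psi$-filtration.
Suppose that $H = P$, or that $H = Q$ and $\psi(\tau) > 0$.
There are constants $c_r$ such that every linear form on $A$ that vanishes on some $A_n$ extends to a phase on $H$ for which all points $q$ with $\psi(q) \leq n - c_r$ are $r$-flat.
\end{lemma}
\begin{proof}
Let $\overline A = \varprojlim A/A_n$.
In both cases $H$ has a normal subgroup that is an ascending HNN extension of a polycyclic group $H_0 \leq \ker\psi$, with stable letter $t$ satisfying $tH_0t^{-1} \leq H_0$ and $\psi(t) > 0$.
Its cohomology with coefficients in $\overline A$ is that of the cone of $1 - t^*$ on $\Hom_{H_0}(F_*,\overline A)$, where $F_*$ is a resolution of finite type.
The map $t^*$ involves the action of $t^{-1}$ on $\overline A$ and so lowers the filtration.
Thus $1 - t^*$ is invertible, and $H^*(H;\overline A) = 0$.

It follows that $A \to \overline A$ extends to a derivation $d \colon \pi^{-1}(H) \to \overline A$.
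Compose $d$ with the given form.
Since $d(gg') - d(g) = \pi(g)d(g')$, it suffices to choose $c_r$ such that $d$ maps the ball of radius $r$ into the closure of $A_{c_r}$.
\end{proof}

\begin{proposition}\label{prop:two-walls}
Let $\psi$ be a character.
Let $w$ assign a finite subset of $\Z$ to each $a \in A$ such that $w(a+b) \subseteq w(a) \cup w(b)$ and $w(qa) = \psi(q) + w(a)$.
Then $w(a)$ is empty for all $a$.
\end{proposition}
\begin{proof}
Suppose that $w(a) \neq \emptyset$.
The spaces $A_n = \{b \mid w(b) \subseteq (-\infty,n]\}$ form a $\psi$-filtration, and $a \in A_n \setminus A_{n-1}$ for some $n$.
By Citation~\ref{cit:roseblade}, the $P_\psi$-submodule of $A/A_{n-1}$ generated by $a$ has a non-zero finite quotient.
This gives a linear form $x^+$ on $A$ that vanishes on $A_{n-1}$, and a finite set $\Phi$ such that $x^+(p\Phi) \neq 0$ for all $p \in P_\psi$.
In the same way we obtain a form $x^-$ for $-\psi$ and $-w$.

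Fix $t \in P$ with $\psi(t) > 0$.
Extend $x^+ \circ t^{-L}$ and $x^- \circ t^{L}$ to phases on $P$ by Lemma~\ref{lem:phase}, and let $\xi_L$ be their sum.
For large $L$, each summand vanishes on the vectors that witness the non-vanishing of the other.
So the two walls $t^{\pm L}P_\psi$ are blocked by a fixed finite set.
For a suitable constant $C$, the points of $P$ with $\abs{\psi} \leq L\psi(t) - C$ are $r$-flat.
Let $z_L$ consist of the terms of $[P]$ with all vertices in this slab.
Proposition~\ref{prop:pairing} applies with $X = P$ and gives $c([P]) = c(z_L) = 0$, a contradiction.
\end{proof}

The second application needs only one wall, but two cycles.
Let $\mathbf{E}$ be the unipotent $\Q$-group associated with a term $E_j$, and let $\widehat{E}_j$ be the closure of $E_j$ in the group of finite adelic points of $\mathbf{E}$.
It is an open subgroup, and $E_j$ is discrete in $\mathbf{E}(\R) \times \widehat{E}_j$.

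\begin{proposition}\label{prop:one-wall}
Let $(A_n)$ be a $\psi$-filtration with $\psi(\tau) > 0$.
Let $u \in \widehat{E}_j$ be such that $t^{-1}ut$, for $t \in P$, tends to $1$ as $\psi(t) \to -\infty$ and leaves every compact set as $\psi(t) \to \infty$.
Let $O \leq \widehat{E}_j$ be a compact open subgroup, and let $Y$ be the set of elements of $E_j$ that lie in $O$ or in $t^{-1}utO$ for some $t \in P$.
Then no linear form $x$ vanishing on some $A_n$ satisfies $x(py\Phi) \neq 0$ for a finite set $\Phi$ and all $p \in P_\psi$, $y \in Y$.
\end{proposition}
\begin{proof}
Suppose that $x$ exists.
Since $E_j \cap O$ is cocompact in $\mathbf{E}(\R)$, there is a compact set $\Omega \subseteq \mathbf{E}(\R)$ such that each coset $gO$ contains an element $e(g) \in E_j \cap \Omega$.
We take $e(g) = 1$ for $g \in O$.
Put $u_L = \tau^{-L}u\tau^L$ and
\[
\beta_L \colon P \to Q, \qquad \beta_L(t) = t\, e(t^{-1}u_Lt).
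\]
For a generator $s$ of $P$, the element $\beta_L(t)^{-1}\beta_L(ts)s^{-1} \in E_j$ lies in the compact set $\Omega^{-1}s\Omega s^{-1} \times OsOs^{-1}$.
So the maps $\beta_L$ are uniformly Lipschitz.
Their images lie in $X = P(E_j \cap \Omega)$, which is transverse to $\Gamma$ because $\Gamma$ is bounded in the finite adeles.
For the same reason $\beta_L(P)$ eventually avoids any given bounded neighborhood of $\Gamma$.
Hence $c$ takes the value $c([P]) \neq 0$ on the cycle $[P] - \beta_L[P]$ for large $L$.
On the vertices of this cycle $\psi$ is bounded below, as $\beta_L(t) = t$ when $\psi(t)$ is sufficiently negative.

Extend $x \circ \tau^{-L}$ to a phase $\xi_L$ on $Q$ by Lemma~\ref{lem:phase}.
The points $t$ and $\beta_L(t)$ with $t \in \tau^LP_\psi$ are $\Phi$-blocked.
For a suitable constant $C$, all points with $\psi \leq L\psi(\tau) - C$ are $r$-flat.
The part $z_L$ of $[P] - \beta_L[P]$ in this half-space now contradicts Proposition~\ref{prop:pairing}.
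\end{proof}

\section{Generic freeness}\label{sec:generic}

Let $R$ be the group algebra over $\F_\ell$ of a torsion-free nilpotent group.
It is a domain, and it is coherent because it is a direct limit of Noetherian rings under flat maps.
For a proper ideal $I$, we call a module \emph{$I$-null} if each of its elements is killed by an element of $1+I$.

\begin{lemma}\label{lem:null}
A finitely generated module $M$ is $I$-null if and only if $M = IM$.
The set $1+I$ is an Ore set.
Consequently, the $I$-null modules are closed under submodules, quotients, extensions and sums, and an inclusion with $I$-null cokernel induces an isomorphism modulo $I$.
\end{lemma}
\begin{proof}
Let $M = IM$ and $a \in M$.
These relations involve only a finitely generated subgroup, so we may assume that $R$ is Noetherian.
Then $Ra = Ra \cap I^nM \leq Ia$ by Citation~\ref{cit:AR}.
Applied to $R/Rs$ with $s \in 1+I$, this is the Ore condition.
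The rest follows because localization is exact and does not change $M/IM$.
\end{proof}

\begin{definition}
A \emph{test} on $E_j$ is an ultrafilter on the set of proper $Q$-invariant ideals of finite codimension in $R_j$.
The words ``almost all $I$'' refer to this ultrafilter.
An $R_j$-module is \emph{negligible} if each of its elements is killed by a finitely generated left ideal $J$ with $I + J = R_j$ for almost all $I$.
A cyclic module $V$ is \emph{critical} if $V \neq IV$ for almost all $I$ and every proper quotient of $V$ is negligible.
\end{definition}

By Lemma~\ref{lem:null} and coherence, negligible modules are closed under submodules, quotients, extensions and sums.
They are also closed under twisting by elements of $Q$.
A finitely generated negligible module is $I$-null for almost all $I$.
Non-zero cyclic submodules of a critical module are critical.
In particular a critical module has no non-zero negligible submodule.

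We will use localization at this torsion class~\cite[Chapter IX]{Stenstrom}.
A module $M$ without non-zero negligible submodules has a largest essential extension $\widetilde M$ with negligible quotient, its \emph{closure}.
Homomorphisms, and maps that are semilinear with respect to elements of $Q$, extend uniquely to closures.
The closures form an abelian category, in which $\widetilde V$ is simple if $V$ is critical.

The next lemma is proved by Hall's filtration argument~\cite{Hall}.

\begin{lemma}\label{lem:hall}
Let $E_j \leq H \leq Q$ with $H/E_j$ poly-$\Z$, and let $V$ be a critical $R_j$-module.
Let $W$ be an $\F_\ell H$-module that is generated by an image of $V$.
\begin{enumerate}
\item Every ascending chain of submodules of $W$ eventually has negligible factors.
\item There is a subset $T \subseteq H$ such that $\bigoplus_{t \in T} tV \to W$ is injective and its cokernel is $I$-null for almost all $I$.
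\end{enumerate}
\end{lemma}
\begin{proof}
Both claims are clear for $H = E_j$.
Let $H = H' \rtimes \langle t \rangle$ and assume them for $H'$.
Let $W'$ be the $H'$-submodule generated by the image of $V$.
For (1), pull the chain back to $\bigoplus_{n \geq 0} t^nW'$ and apply the induction hypothesis to the submodules of leading coefficients, as in Hilbert's basis theorem.

For (2), filter $W$ by adding $W', tW', t^2W', \dots$ and afterwards $t^{-1}W', t^{-2}W', \dots$.
Up to twisting, the factors in the first part are $W'/J_0, W'/J_1, \dots$ with $J_0 \leq J_1 \leq \cdots$, and the factors in the second part are all the same quotient of $W'$.
Choose $n$ such that $J_i/J_n$ is negligible for $i \geq n$.
A subset of $H'$ that works for $W'/J_n$ works for all these $W'/J_i$, with the same ideals $I$.
Indeed, a direct sum of critical modules meets a negligible module trivially.
So we need the induction hypothesis for only finitely many modules, and we let $T$ be the union of the translated subsets.
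\end{proof}

\begin{lemma}\label{lem:nullstellensatz}
Let $U'$ be a $Q$-invariant subgroup of finite index in a factor $U$.
There are proper $Q$-invariant ideals $\mathfrak{n}_i$ of finite codimension in $\F_\ell U'$ such that every non-zero element is a unit modulo $\mathfrak{n}_i$ for all large $i$.
\end{lemma}
\begin{proof}
Choose a prime $p \neq \ell$ and an embedding of $k = U \otimes \Q$ into $\Q_p$ that maps $U$ into $\Z_p$ and the image of $Q$ into $\Z_p^\times$.
Let $\mathfrak{n}_i$ be the common kernel of the maps $u \mapsto \zeta^u$, where $\zeta \in \overline{\F}_\ell$ runs over the primitive $p^i$th roots of unity.
There is an $i_0$ such that $\zeta$ has degree $p^{i-i_0}$ over $\F_\ell(\zeta^{p^{i-i_0}})$ for all $i \geq i_0$.
Thus powers of $\zeta$ whose exponents are distinct modulo $p^{i-i_0}$ are linearly independent, which proves the claim.
\end{proof}

\section{The structure of the module}\label{sec:rank}

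Our goal in this section is the following result.

\begin{theorem}\label{thm:finite-rank}
The module $A$ is torsion-free of finite rank over $R_1 = \F_\ell Z$.
\end{theorem}

We construct inductively a test $\omega_j$ on $E_j$ and a critical submodule $V_j = R_jv_j$ of $A$.
The tests will be \emph{compatible}: for every set of ideals in $\omega_j$, almost every ideal for $\omega_{j+1}$ contains a member of this set.
Hence an $R_{j+1}$-module that is negligible for $\omega_j$ is negligible for $\omega_{j+1}$.
For $j = 0$ the only ideal is $0$, and every line in $A$ is critical.
The first step will show that $A$ is $R_1$-torsion-free and that $R_1$-torsion modules are negligible.
We may therefore assume these two facts when $j \geq 1$.

Fix $j < m$ and write $U = E_{j+1}/E_j$ and $s = \rk U$.
Let $U_0 \leq U$ be finitely generated such that the groups $U_n = \tau^nU_0\tau^{-n}$, $n \in \Z$, decrease and have union $U$.
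Let $H_n \leq E_{j+1}$ be the preimage of $U_n$.
Each $H_n$ surjects onto every finite quotient of $E_{j+1}$.
To see this, note that in a $\tau$-invariant finite quotient all $H_n$ have images of the same order.

\subsection{A dichotomy}

Let $I$ be a proper $Q$-invariant ideal of finite codimension in $R_j$.
The image of $E_{j+1}$ in $R_{j+1}/IR_{j+1}$ is finite-by-abelian.
So a suitable power of it is central, torsion-free, $Q$-invariant and of finite index.
We identify this power with a subgroup $U_I$ of $U$, and take $U_I = U$ if $j = 0$.

Let $a \in A$ and let $U' \leq U$ be finitely generated of rank $s$.
Let $M$ be the module generated by $a$ over the preimage of $U'$.
Then $M/IM$ is finitely generated over $\F_\ell[U_I \cap U']$.
We write $\Delta_I(a) \subseteq \Hom(U,\R)$ for the tropical variety of its support.

A maximal ideal $\mathfrak{n}$ lies outside this support precisely if $M$ is null for the ideal generated by $I$ and $\mathfrak{n}$.
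By Lemma~\ref{lem:null}, supports are therefore monotone under inclusions, and the support of a sum is the union of the supports.
Enlarging $U'$ replaces $M$ by a finite sum of conjugates with the same support.
So $\Delta_I(a)$ does not depend on $U'$, and
\[
\Delta_I(a+b) \subseteq \Delta_I(a) \cup \Delta_I(b), \qquad \Delta_I(qa) = q\Delta_I(a).
\]
Let $d_I$ be the largest dimension of the sets $\Delta_I(a)$.
It is attained at $v_j$.
For $j = 0$ we arrange this by the choice of $v_0$.
For $j \geq 1$ it holds because a non-zero element of the central subring $R_1$ multiplies $A$ injectively into the $Q$-module generated by $v_j$.

\begin{lemma}\label{lem:dichotomy}
We have $d_I = s$ or $d_I \leq 0$.
\end{lemma}
\begin{proof}
Otherwise let $\mathcal{L}$ be the span of a cone of dimension $d_I$ in $\Delta_I(v_j)$.
This is a proper non-zero rational subspace, so its stabilizer has infinite index in $Q$.
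The stabilizer contains $N$, so some character $\psi$ vanishes on it.
The finite sets
\[
w(a) = \{\psi(q) \mid q\mathcal{L} \text{ is spanned by a cone of } \Delta_I(a)\}
\]
contradict Proposition~\ref{prop:two-walls}.
\end{proof}

We call the step \emph{transcendental} if $d_I = s$ for almost all $I$, and \emph{algebraic} otherwise.

\subsection{Transcendental steps}

For each $I$ take ideals $\mathfrak{n}_i \leq \F_\ell U_I$ as in Lemma~\ref{lem:nullstellensatz}.
Let $\omega_{j+1}$ consist of the sets that contain the ideal $(I,\mathfrak{n}_i) \leq R_{j+1}$ for almost all $I$ and, given $I$, for almost all $i$ with respect to a fixed free ultrafilter.

\begin{lemma}\label{lem:transcendental}
In a transcendental step, $V_{j+1} = R_{j+1}v_j$ is critical for $\omega_{j+1}$.
\end{lemma}
\begin{proof}
If $d_I = s$, then $M/IM$ has full support for $a = v_j$ and every $U'$.
So $V_{j+1}$ is not null for any $(I,\mathfrak{n}_i)$.

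Consider a proper quotient and fix a total order on the group $U$.
After a translation, the kernel contains an element $v + v'$ with $0 \neq v \in V_j$ and $v' \in \sum_{u \in \Theta} uV_j$.
Here $\Theta \subseteq E_{j+1}$ is a finite set whose image in $U$ is negative.
As $V_j/R_jv$ is negligible, there is a finitely generated left ideal $J \leq R_j$ with $Jv_j \subseteq R_jv$ and $I + J = R_j$ for almost all $I$.
Hence our quotient is an image of a finitely presented module $C = R_{j+1}e$ in which $Je \subseteq \sum_{u \in \Theta} uR_je$.

For almost all $I$, the finite dimensional image $F$ of $R_je$ in $C/IC$ thus satisfies $F \subseteq \sum_{u \in \Theta} uF$.
It follows that the translates of $F$ by a box of side $n$ span a space of dimension $O(n^{s-1})$.
So $C/IC$ is a torsion module over $\F_\ell U_I$, and $C = (I,\mathfrak{n}_i)C$ for large $i$.
\end{proof}

If the step $j = 0$ is transcendental, then $V_1$ is free over $R_1$.
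The torsion submodule of $A$ then has infinite index and hence vanishes.
Torsion modules are negligible for $\omega_1$ by Lemma~\ref{lem:nullstellensatz}.

\subsection{Algebraic steps}

Suppose now that the step is algebraic.
If $j = 0$, then $A$ is simple.
Indeed, each $\F_\ell U_0a$ is finite, and $U_0$ surjects onto the finite quotients of $Z$.
If $A$ were residually finite, then $\F_\ell U_0a$ would be $Z$-invariant.
As $A$ is finitely generated, a subgroup of finite index in $Z$ would act trivially, contrary to Lemma~\ref{lem:faithful}.

The largest negligible submodule of $A$ is $Q$-invariant and meets $V_j$ trivially, so it vanishes.
We can thus form the closure $\widetilde A$, on which $Q$ acts.
For $j \geq 1$ all closures are $K$-vector spaces.
Since non-zero submodules of $A$ have finite index, we obtain:
\begin{equation}\label{eq:contains}
\parbox{0.8\textwidth}{Every non-zero $Q$-submodule of $\widetilde A$ contains $A$, provided that it is a $K$-subspace if $j \geq 1$.}
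\end{equation}

Apply Lemma~\ref{lem:hall} to $M = \F_\ell H_0v_j$.
The set $T$ is finite because $M/IM$ is finite for almost all $I$.
So $\widetilde M$ is a finite direct sum of simple objects.
Let $S$ be a non-zero subobject of least length that is invariant under some $H_n$.
Then each $qS$ is invariant under $H_n$ for large $n$, and has no proper non-zero invariant subobject.
By~\eqref{eq:contains}, the module $B = \sum_{q \in Q} qS$ contains $A$.

\begin{lemma}\label{lem:star}
There is an action $*$ of $E_{j+1}$ on $B$ with the following properties.
\begin{enumerate}
\item For $b \in B$ and large $n$, we have $h * b = hb$ for all $h \in H_n$.
\item $q(h*b) = (qhq^{-1}) * qb$ for all $q \in Q$.
\item There is a test $\omega_{j+1}$, compatible with $\omega_j$, such that $R_{j+1} * v$ is critical for every non-zero $v \in S$.
Its proper quotients are negligible for $\omega_j$.
\end{enumerate}
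\end{lemma}
\begin{proof}
Call $qS$ and $q'S$ equivalent if they are isomorphic over some $H_n$.
Then $B$ is the direct sum of the corresponding isotypic components, and $Q$ permutes them transitively.
No character $\psi$ vanishes on the stabilizer of the class of $S$.
Otherwise the set of values $\psi(q)$ for which $a \in A$ has a non-zero component in the class of $qS$ would contradict Proposition~\ref{prop:two-walls}.
So the stabilizer contains an element $g \in N\tau^e$ with $e > 0$.

Hence there are an index $n$ and a bijection $\gamma$ of $S$ with $\gamma h = (ghg^{-1})\gamma$ for all $h \in H_n$.
The formula
\[
h * b = \gamma^{-i}(g^ihg^{-i})\gamma^i b \qquad (i \text{ large})
\]
extends the action of $H_n$ on $S$ to $E_{j+1}$.

Let $S_0 \leq S$ be a finitely generated $R_j$-submodule with negligible quotient.
A given semilinear endomorphism of $S$ preserves the localization of $S_0$ at $1+I$ for almost all $I$.
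Apply this to $\gamma^{\pm1}$ and to generators of $H_n$ modulo $E_j$.
We see that for almost all $I$ the action $*$ descends to the non-zero finite module $S_0/IS_0$, which we call the fibre of $S$.

Let $I'$ be generated by $I$ and the augmentation ideal of a characteristic subgroup of finite index in $E_{j+1}$ that acts trivially on this fibre.
Let $\omega_{j+1}$ be the image of $\omega_j$ under $I \mapsto I'$.
For $0 \neq v \in S$, every non-zero submodule of $V = R_{j+1} * v$ has closure $S$.
So the proper quotients of $V$ are negligible for $\omega_j$.
Moreover $V$ and $S_0$ have the same localization for almost all $I$, which gives $V \neq I'V$.
This proves (3).

Transport $*$ to each $qS$ by the formula in (2).
We claim that every $H_n$-linear map $f$ between finite direct sums of such modules commutes with $*$.
For $h \in E_{j+1}$, the $R_j$-linear map $(h*)f(h*)^{-1} - f$ vanishes on almost all fibres, because $H_n$ surjects onto the finite quotients of $E_{j+1}$.
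On the other hand, a non-zero map between semisimple objects restricts to a split injection on some summand, and so is non-zero on almost all fibres.
This proves the claim.

The kernel of a summation map $\bigoplus q_iS \to B$ with finitely many summands is also the kernel of an $H_n$-linear projection.
It is thus invariant under $*$.
So the actions fit together to an action on $B$ satisfying (1) and (2).
\end{proof}

By Lemma~\ref{lem:star}(2), the operator $\theta(h) = h \circ (h*)^{-1}$ commutes with the action $*$.
Hence $\theta$ is an action of $U$ on $B$ by $R_j$-linear maps, and it is normalized by $Q$.
Each vector is fixed by some $U_n$.
Therefore $\theta$ extends to an action with open stabilizers of
\[
\overline U = \varprojlim U/U_n = \prod_{\abs{\tau}_{\mathfrak p} < 1} k_{\mathfrak p},
\]
where $\mathfrak p$ runs over finite places of $k = U \otimes \Q$.

\begin{proposition}\label{prop:theta}
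The action $\theta$ is trivial.
\end{proposition}
\begin{proof}
Suppose that $k_{\mathfrak p}$ acts non-trivially.
Let $\psi$ be the character given by the valuation at $\mathfrak p$, and let $B_n$ be the fixed space of $\mathfrak p^n \leq k_{\mathfrak p}$.
Then $qB_n = B_{n+\psi(q)}$ and $\psi(\tau) > 0$.

Assume first that $\mathfrak p \nmid \ell$.
Let $e_n \colon B \to B_n$ be the averaging projection.
The vectors killed by some $e_n$ form a non-zero submodule, which contains $A$ by~\eqref{eq:contains}.
So the sets $w(a) = \{n \mid e_na \neq e_{n-1}a\}$ are finite, and they are non-empty for $a \neq 0$.
This contradicts Proposition~\ref{prop:two-walls}.

Assume now that $\mathfrak p \mid \ell$.
We verify the situation excluded in Proposition~\ref{prop:one-wall} for $A_n = A \cap B_n$ and the term $E_{j+1}$.
Pick $0 \neq a \in S \cap A$.
As $a$ generates $B$ up to a negligible quotient, it is not fixed by $k_{\mathfrak p}$.
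So $a \in B_n \setminus B_{n-1}$ for some $n$.
Let $H = E_{j+1}P_\psi$ act on $B_n/B_{n-1}$, where $E_{j+1}$ acts by $*$.
Let $W$ be generated by $a$ under $H$ and $\theta(k_{\mathfrak p})$, and let $\overline W$ be its module of $k_{\mathfrak p}$-coinvariants.

We claim that $\overline W$ is not negligible for $\omega_j$.
Otherwise $Ja$ vanishes in $\overline W$ for a left ideal $J$ as in the definition of negligibility.
As $J$ is finitely generated, this already happens in the coinvariants of $W$ under some $\mathfrak p^{-i}$.
That subgroup is normalized by $H$, so its coinvariants are negligible.
It acts on $W$ through a finite $\ell$-group, whose augmentation ideal is nilpotent.
Hence $W$ is negligible.
This is impossible, because $B_n/B_{n-1}$ embeds into a product of copies of $B$.

So the critical module $R_{j+1} * a$ embeds into $\overline W$ and generates it over $H$.
By Lemma~\ref{lem:hall} for $\omega_{j+1}$, we have $\overline W \neq I'\overline W$ for almost all $I'$.
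Citation~\ref{cit:roseblade} then provides a non-zero finite quotient of $\overline W$.
Choose a linear form on this quotient that is non-zero on $a$.
Pull it back to $W$ and extend it to a form $x$ on $B$ that vanishes on $B_{n-1}$.

Each element of the finite group through which $H$ acts on that quotient has a representative $ph$ with $p \in P_\psi$ and $h * a = ha$.
Let $\Phi \subseteq A$ consist of the corresponding finitely many vectors $pha$.
Let $O \leq \widehat E_{j+1}$ be a compact open subgroup whose image in $\overline U$ fixes $\Phi$ pointwise.
If the image of $y \in E_{j+1}$ in $\overline U$ lies in $k_{\mathfrak p}$ modulo the image of $O$, then $yb$ and $y*b$ have the same image in $\overline W$ for all $b \in \Phi$.
Consequently $x(py\Phi) \neq 0$ for all such $y$ and all $p \in P_\psi$.

It remains to find an element $u$ as in Proposition~\ref{prop:one-wall} whose image lies in $k_{\mathfrak p}$.
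Let $\mathfrak e$ be the Lie algebra of $E_{j+1}$ over $\Q_\ell$.
The finitely generated unipotent group $P \cap N$ acts boundedly on $\mathfrak e$.
So for $t,t' \in P$ the conjugates $t^it't^{-i}$, $i \in \Z$, are bounded.
Hence $P$ preserves the decomposition of $\mathfrak e$ according to the absolute values of the eigenvalues of $t$.
As $P$ is triangularizable, there is an invariant summand on which every eigenvalue of every $t \in P$ has absolute value $\abs{t}_{\mathfrak p}$, and its image in $U \otimes \Q_\ell$ contains $k_{\mathfrak p}$.
The finitely generated group $P_\psi$ acts boundedly on this summand.
We take for $u$ the exponential of a vector in it that maps to a non-zero element of $k_{\mathfrak p}$.
It lies in the open subgroup $\widehat E_{j+1}$ since $\tau^iu\tau^{-i} \to 1$.
\end{proof}

Thus $*$ is the given action.
We put $V_{j+1} = R_{j+1}v$ with $0 \neq v \in S \cap A$, which completes the algebraic step.
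For $j = 0$ we would obtain a finite $Z$-submodule that generates $A$, contrary to Lemma~\ref{lem:faithful}.
So the first step is transcendental, as announced.

\begin{proof}[Proof of Theorem~\ref{thm:finite-rank}]
Let $W \leq A$ be the $Q$-submodule generated by $V_m$.
It has finite index in $A$.
For every $j \geq 1$ and every invariant ideal $I \leq R_j$ of finite codimension we have $IW \neq 0$, so $W/IW$ is finite.
Now apply Lemma~\ref{lem:hall} with $j = m$ and $H = Q$.
We find that $T$ is finite and non-empty, and that $W \neq IW$ for $\omega_m$-almost all $I$.

If a step $j \geq 1$ were transcendental, the finiteness of $W/IW$ would give $W = (I,\mathfrak n_i)W$ for large $i$.
By compatibility, $W = IW$ would hold for $\omega_m$-almost all $I$.
So all steps but the first are algebraic.

We show by induction on $j \geq 1$ that $V_j$ has finite rank over $R_1$ and that its proper quotients are $R_1$-torsion.
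This is clear for $j = 1$.
If it holds for $j$, then $KA = \sum_q qKV_j$ is a semisimple module over $K \otimes_{R_1} R_j$.
Hence every $R_j$-subquotient of $A$ that is not $R_1$-torsion contains a critical submodule.
In particular, it is neither negligible nor $I$-null for almost all $I$.
Now $V_{j+1}$ lies in the object $S$ of finite length, and its proper quotients are negligible for $\omega_j$.
This gives the claim for $j+1$.

For $j = m$ the same observation shows that $W/\bigoplus_{t \in T} tV_m$ is torsion.
So $W$ and $A$ have finite rank.
\end{proof}

\section{The two remaining cases}\label{sec:cases}

\begin{proposition}\label{prop:cases}
One of the following holds.
\begin{enumerate}
\item $Q = Z \rtimes P$, and $P$ acts faithfully on $Z$.
\item There is a bad extension with $Q = N \rtimes \langle \tau \rangle$, where $N \cong \Z[1/\ell]^n$ is a multiplicative subgroup of a field $F$ of transcendence degree one over $\F_\ell$.
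The module $A$ spans a finite dimensional $F$-space, on which $N$ acts by scalars and $\tau$ acts semilinearly with respect to $f \mapsto f^\kappa$ for a power $\kappa > 1$ of $\ell$.
\end{enumerate}
\end{proposition}
\begin{proof}
The centralizer $C_Q(Z) \geq N$ acts faithfully and $K$-linearly on the finite dimensional space $KA$.
It is virtually triangularizable.
It is torsion-free, while unipotent elements have finite order, so it is virtually abelian.
Pass to a subgroup of finite index in $Q$, containing $Z$, in which this centralizer $C$ is abelian and which fixes a maximal ideal $\mathfrak m$ of the finite dimensional algebra $K[C]$.
Replace $A$ by its image modulo $\mathfrak m$.
By Lemma~\ref{lem:faithful}, $C$ embeds into the multiplicative group of $F = K[C]/\mathfrak m$.
This field has transcendence degree $s = \rk Z$.

Let $C_0 \leq C$ be finitely generated of full rank with $\tau C_0\tau^{-1} \leq C_0$, and let $F_0 = \F_\ell(C_0)$.
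The real valuations of $F$ define a $Q$-invariant tropical variety of dimension $s$ in $\Hom(C,\R)$.
It spans this space, because an element with trivial valuations is a root of unity.

Suppose that $s \geq 2$.
A subgroup of finite index preserves the spans of all maximal cones.
One of these spans maps isomorphically onto $\Hom(Z,\R)$ and so has no invariant rational hyperplane.
By connectedness through codimension one, all the spans coincide.
Hence $\rk C = s$.
Whenever $\rk C = s$ we are in case (1), because the original group $Q/Z$ is torsion-free.

Suppose that $s = 1$ and $\rk C \geq 2$.
Let $\Sigma$ be the set of geometric points of the curve of $F_0$ at which $C_0$ has zeros or poles, and let $g$ be the genus.
Then $\abs{\Sigma} \geq 3$.
The self-map of the curve induced by $\tau$ pulls $\Sigma$ back to $\Sigma$.
By the Riemann--Hurwitz formula, its separable degree $d$ satisfies
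\[
2g-2+\abs{\Sigma} \geq d\,(2g-2+\abs{\Sigma}),
\]
so $d = 1$.
As $F_0$ has only finitely many automorphisms, a power of $\tau$ acts as $f \mapsto f^\kappa$.
We have $\kappa > 1$ because $\tau$ is not a unit on $Z$.
It follows that $C = N \cong \Z[1/\ell]^n$.
The same argument applies to $t\tau^i$ for any $t \in Q$ and large $i$.
So $Q/N$ has rank one, and a subgroup of finite index is as in (2).
\end{proof}

\subsection{The Frobenius case}

\begin{proposition}\label{prop:frobenius}
Case $(2)$ of Proposition~\ref{prop:cases} does not occur.
\end{proposition}
\begin{proof}
A bijective Frobenius-semilinear map over an algebraically closed field has a non-zero fixed vector.
Applied to the $F$-linear forms on $FA$ with values in $\overline F$, this gives a non-zero $Q$-equivariant map $\phi \colon A \to \overline F$.
Here $\tau$ acts on $\overline F$ by $f \mapsto f^\kappa$.
As $H^*(N;\overline F) = 0$, the map $\phi$ extends to a derivation $d \colon G \to \overline F$.
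Its values lie in the perfect closure $F_\infty$ of a global function field $F_1$.
We may assume that $F_1$ contains $N_0$ and a non-zero element $a \in \phi(A)$.
Choose $b \in \phi(A) \setminus F_1$.

By the product formula, the places of $F_1$ positively span $\Hom(N,\R)$.
Let $\Sigma$ be a minimal set of places that does so.
Let $\mathfrak q$ be a further place at which $N$ consists of units, and fix uniformizers $\varpi_v$ at all these places.
We pass to a subgroup of finite index and replace $a$ by some $\tau^ia$, so that the following hold at these places:
\begin{itemize}
\item the elements of $N$ have leading coefficient $1$,
\item the residue fields lie in $\F_\kappa$,
\item $(\kappa-1)v(a) \in v(N_0)$ for $v \in \Sigma$.
\end{itemize}
Choose $l_v > 0$ with $-l_v \equiv v(a)$ modulo $v(N_0)$.
The inequalities $v \geq -l_v$ define a compact polytope $\Pi \subseteq N \otimes \R$ with one facet for each $v \in \Sigma$.

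Let $x_{v,L} \colon F_\infty \to \F_\ell$ take the coefficient of $\varpi_v^{-l_v\kappa^L}$ and then apply a fixed linear form that is non-zero on the leading coefficient of $a$.
Using reduction at $\mathfrak q$, choose a linear form $y$ on $F_\infty$ that vanishes on $F_1$ and satisfies $y(ub) = 1$ for all $u \in N_0$.
We consider the phases
\[
\xi_L = \Big(y \circ \tau^{L} + \sum_{v \in \Sigma} x_{v,L}\Big) \circ d
\]
and the set $X = \{\tau^ju \mid j \in \Z,\ u \in N_0\}$.
The phases tend to $0$ pointwise.
Since $\tau^ju$ maps $f$ to $(uf)^{\kappa^j}$, we can read off the following.
\begin{enumerate}[(a)]
\item Given $r$, there is a constant $C$ such that $\tau^ju$ is $r$-flat whenever $j \geq C - L$ and $v(u) > C - l_v\kappa^{L-j}$ for all $v \in \Sigma$.
\item Let $\abs{j} \leq L$.
Suppose that $v(ua) \geq -l_v\kappa^{L-j}$ for all $v \in \Sigma$, with equality for exactly one $v$.
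Then $\tau^ju$ is blocked by a preimage of $a$.
\item If $v(ub) > -l_v\kappa^{2L}$ for all $v \in \Sigma$, then $\tau^{-L}u$ is blocked by a preimage of $b$.
\end{enumerate}
By the choice of $l_v$, each equation in (b) is solvable in $N_0$.
Hence there is a constant $C'$ such that the elements $u$ in (b) are $C'$-dense in the boundary of $\kappa^{L-j}\Pi$ as soon as $L-j \geq C'$.

The group $Q$ is the fundamental group of the mapping torus of an endomorphism of the $n$-torus.
Its universal cover is the product of $\R^n$ with a tree.
The preimage of the axis of $\tau$ carries a non-zero locally finite cycle of top dimension, and lies at bounded distance from $X$.
This yields a cycle $z$ with vertices in $X$ that is non-zero in $H_{n+1}(Q;\C^Q)$.
So $c(z) \neq 0$ for some $\Gamma$-cocycle $c$, where $\Gamma$ is trivial.

Let $z_L$ consist of the terms of $z$ whose vertices satisfy the inequalities in (a) and $j \leq L - C'$.
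This is a finite chain, and $c(z_L) = c(z)$ for large $L$.
Each vertex of $\partial z_L$ is at uniformly bounded distance from a point as in (b) or (c).
Near the top level this holds because $\kappa^{L-j}\Pi$ has bounded diameter there.
We have reached a contradiction with Proposition~\ref{prop:pairing}.
\end{proof}

\subsection{The affine case}

From now on $Q = Z \rtimes P$ with $Z \leq k$ and $P \leq k^\times$.
We write $R = R_1$.
This is a domain with greatest common divisors, whose units are the monomials.

\begin{lemma}\label{lem:lattice}
If $\rk Z \geq 2$ and $\rk P \geq 2$, then $A$ lies in a $Q$-invariant finitely generated projective $R$-submodule of $KA$.
\end{lemma}
\begin{proof}
For a rational line $\lambda \subseteq k$, let $R_\lambda$ be the localization of $R$ at the non-zero elements whose Newton polytope has no edge parallel to $\lambda$.
Writing fractions in lowest terms, we see that $R = \bigcap_\lambda R_\lambda$.
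Choose $t \in P$ no power of which is rational, and a free $R$-module $M_0$ that spans $KA$.

For a non-zero $f \in R$, the element $t^nf$ is a unit in $R_\lambda$ if $\abs{n}$ is large.
Hence the modules $R_\lambda t^{\pm n}M_0$ stabilize as $n \to \infty$.
The limits $M^\pm_\lambda$ do not depend on $M_0$, so $pM^\pm_\lambda = M^\pm_{p\lambda}$ for all $p \in P$.
Choose $f \neq 0$ such that $M_0$ and $tM_0$ agree after inverting $f$.

Suppose that $M^+_\lambda \neq M^-_\lambda$.
The elements of $R_\lambda$ that multiply each of these free modules into the other form a proper principal ideal.
The longest edge parallel to $\lambda$ of the Newton polytope of a generator in $R$ is a non-zero vector, which is well defined up to sign.
So $P$ acts with finite stabilizers on the set of these lines.
But this set is contained in the $\langle t \rangle$-orbits of the finitely many edge directions of $f$, which contradicts $\rk P \geq 2$.
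Thus $M_\lambda = M^+_\lambda = M^-_\lambda$ for all $\lambda$.

We have $M_\lambda = R_\lambda M_0$ unless $\lambda$ is an edge direction of $t^nf$ for some $n \geq 0$ and also for some $n < 0$.
This leaves finitely many lines.
After rescaling $M_0$, we have $M_\lambda \subseteq R_\lambda M_0$ for all $\lambda$, with equality for all but finitely many.
Therefore the $Q$-invariant module $M = \bigcap_\lambda M_\lambda$ equals $M_0 \cap t^nM_0$ for large $n$.
It is finitely presented because $R$ is coherent.

The first non-zero Fitting ideal $J$ of $M$ is $P$-invariant.
It is extended from an ideal $J_0$ of $\F_\ell Z_0$, where $Z_0 \leq Z$ is finitely generated of full rank.
The tropical variety of $J_0$ is proper and invariant, so it is contained in $\{0\}$.
Hence $J_0$ has finite codimension, and by invariance so does $J$.
But $R/J$ is free of infinite rank over $\F_\ell Z_0/J_0$.
So $J = R$, and $M$ is projective.

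Finally, $A/(A \cap M)$ is finite.
For each $\lambda$ it is killed by a binomial that is a unit in $R_\lambda$, which gives $A \subseteq M$.
\end{proof}

\begin{proposition}\label{prop:affine}
Case $(1)$ of Proposition~\ref{prop:cases} does not occur.
\end{proposition}
\begin{proof}
Let $A'$ be the projective module of Lemma~\ref{lem:lattice} if that lemma applies, and let $A' = KA$ otherwise.
We claim that $H^i(Z;A') = 0$ for $i \leq 2$.
This is clear for $KA$.
In the projective case, write $Z$ as an ascending union of lattices $Z_n$ of rank $s \geq 2$.
The cohomology $H^*(Z_n;R)$ is concentrated in degree $s$, where it is $\F_\ell[Z/Z_n]$.
Restriction maps a coset to the sum of the cosets contained in it, so the inverse limit vanishes.
This proves the claim.
Hence the inclusion of $A$ extends to a derivation $d \colon G \to A'$.

Choose $a \in A$ and a $K$-linear form $\phi \colon KA \to K$ such that $\phi(a) \in R$ has non-zero constant term.
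In the projective case we also arrange that $\phi(A') \subseteq R$.
Choose an archimedean place $v_0$ of $k$ with $\abs{\tau}_{v_0} > 1$, and a non-zero real linear form $w$ on $k_{v_0}$.
A total order on $Z$ refining $w$ and the reverse order give two embeddings $\iota_+$ and $\iota_-$ of $K$ into fields of Hahn series.

We use a generating set of $G$ that contains $a$ and lifts of $\tau$ and of generators of $N_0$.
As $G$ is of type $\FP_2$ over $\C$, the first homology of the Cayley graph is spanned by loops of length at most some $\rho$.
Let $\Phi \subseteq A'$ be the image under $d$ of the ball of radius $\rho$.
For $t \in P$, let $S_\pm(t) \subseteq Z$ be the union of the supports of the series in $\iota_\pm\phi(t\Phi)$.
Let $\mathcal V$ consist of the archimedean places and the finite places at which $P$ is unbounded.
We claim that there is a constant $C$ such that every $t \in P$ satisfies one of the following conditions, and $t = \tau^{-j}$ with $j \geq 0$ satisfies the second.
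\begin{enumerate}[(a)]
\item For some $v \in \mathcal V$ we have $\abs{z}_v \leq C$ on $S_+(t) \cup S_-(t)$.
\item We have $w \geq -C$ on $S_+(t)$ and $w \leq C$ on $S_-(t)$.
\end{enumerate}

By the product formula there is an $\varepsilon > 0$ such that each $t$ satisfies $\log\abs{t}_v \leq -\varepsilon\lVert t \rVert$ for some $v \in \mathcal V$, where $\lVert t \rVert$ is the word length.
If $\rk Z = 1$ or $\rk P = 1$, we can take $v$ to be finite or equal to $v_0$.
For $t = \tau^{-j}$ we take $v_0$.
Following a straight segment in $P \otimes \R$, write $t$ as a product of generators whose partial products $t_i$ have uniformly bounded $\sum_i \abs{t_i}_v$.

Fix a basis of $KA$.
Each element of $\phi(t\Phi)$ is then a sum of products $\prod_i t_i(f_i)$, where the $f_i$ belong to a fixed finite subset of $K$.
If $v$ is finite, all these functions involve only exponents from a fixed $v$-bounded subgroup of $Z$, which gives (a).
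Let $v$ be archimedean and let $w'$ be a real linear form on $k_v$.
The Gauss valuation defined by $w'$ is at least $-\mathrm{const}\cdot\abs{t_i}_v$ on $t_i(f_i)$.
So it is uniformly bounded below on $\phi(t\Phi)$.
For $w' = \pm w$ this gives (b).
In the projective case the series are polynomials, and we obtain (a) by varying $w'$.
This proves the claim.

Next we choose $z_1 = M\tau^{-J}z_0 \in Z$ with $w(z_1) > 2C+1$ and $\abs{z_1}_v > 2C$ for all $v \in \mathcal V$.
Here $J$ is large, $z_0$ is a generator of $N_0$ or its negative with $0 < w(\tau^{-J}z_0) \leq 1$, and $M$ is a large integer prime to the finite places in $\mathcal V$.
For $b \in A'$, let $x(b)$ be the constant term of $\iota_+\phi(b)$, and let $y(b)$ be the coefficient of $z_1$ in $\iota_-\phi(b)$.
By (a) and (b), for every $q \in Q$ at least one of $x$ and $y$ vanishes on $q\Phi$.

Put $\alpha = \zeta^{x \circ d}$ and $\beta = \zeta^{y \circ d}$, where $\zeta = e^{2\pi i/\ell}$.
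On every ball of radius $\rho$ in $G$, one of these two functions is constant.
So the cochain
\[
(g,g') \mapsto \tfrac12\big(\alpha(g)+\alpha(g')\big)\big(\beta(g')-\beta(g)\big)
\]
vanishes on all short loops, and is the coboundary of a function $f \colon G \to \C$.
Under left translation by $A$, this cochain transforms by the character $\chi = \zeta^{x+y}$.
We have $\chi(a) \neq 1$ and $\chi(z_1a) \neq 1$.
After adding a constant, $f$ transforms by $\chi$ as well.
Note that $f$ is constant along edges on which $\beta$ is constant, and $f - \alpha\beta$ is constant along edges on which $\alpha$ is constant.

Consider the path in $Q$ that runs from $1$ to $\tau^{-J}$, then takes $M$ steps $z_0$, and finally takes $J$ steps $\tau$ to reach $z_1$.
Its vertices are pairs $(z,\tau^{-j})$ along which $w(z)$ increases in steps of at most $1$.
Lift it to a path in $G$ from $1$ to some $g_1$.
By (b) it has a vertex $g$ such that $\beta$ is constant near all vertices up to $g$, and $\alpha$ is constant near all vertices from $g$ on.

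At the first vertex we get $f(1) = f(a) = \chi(a)f(1)$.
So $f(1) = 0$ and hence $f(g) = 0$.
At the last vertex, the relation $g_1a = (z_1a)g_1$ shows in the same way that $f - \alpha\beta$ vanishes at $g_1$ and hence at $g$.
Thus $\alpha(g)\beta(g) = 0$, which is absurd.
\end{proof}

\section{The main result}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the theorem fails, then Lemma~\ref{lem:bad-exists} and Proposition~\ref{prop:normalize} provide the extension studied above.
By Theorem~\ref{thm:finite-rank} and Proposition~\ref{prop:cases} it leads to one of two cases.
These are excluded by Propositions~\ref{prop:frobenius} and~\ref{prop:affine}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Type $\FP_\infty$ over $\Z$ implies type $\FP_\infty$ over $\Q$, and all properties in question are invariant under passing between a group and a subgroup of finite index.
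Now apply Theorem~\ref{thm:main} and Citation~\ref{cit:constructible}.
\end{proof}

We used the solubility of the torsion subgroup to find an infinite abelian factor in it.
Our argument says nothing about locally finite normal subgroups without such a factor.
It therefore leaves open the following consequence of the conjectures in~\cite[Part III]{BK}.

\begin{conjecture}
Every elementary amenable group of type $\FP_\infty$ over $\Q$ is constructible.
\end{conjecture}

\end{document}
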